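\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=3cm]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=magenta]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\Acal}{\mathcal A}
\newcommand{\Scal}{\mathcal S}
\newcommand{\Ecal}{\mathcal E}
\newcommand{\Kcal}{\mathcal K}
\newcommand{\Ucal}{\mathcal U}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\eps}{\varepsilon}
\allowdisplaybreaks

\title[Anharmonic chain beyond shocks]{Hydrodynamics beyond shocks for an anharmonic chain with energy-conserving noise}
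\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study a ring of $N$ anharmonic oscillators perturbed by local random collisions that conserve length, momentum and energy.
The collision rate satisfies $N^{11/12}\le\sigma_N\ll N$, so the noise is absent from the limit equation.
For initial profiles of small total variation, we prove that the three conserved fields converge, under hyperbolic scaling, to the vanishing viscosity solution of the full Euler system.
The solution may contain shocks, contact discontinuities and their interactions.
Earlier derivations for the chain either stop at the first shock, or give up the conservation of energy and identify the limit only along subsequences.
\end{abstract}

\maketitle

\section{Introduction}

A central aim in the theory of hydrodynamic limits is to obtain the Euler equations from Hamiltonian dynamics.
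The ergodicity behind local equilibrium is out of reach for deterministic systems, so one adds a local noise which respects the conservation laws and leaves no trace in the limit.
The relative entropy method \cite{Yau91} then gives the Euler equations for particles in $\R^3$ \cite{OVY93} and for the chain of anharmonic oscillators \cite{BO14}.
This method needs a smooth solution, and the results end when the first shock appears.

Much less is known in the shock regime.
Attractive systems with one conservation law are handled by coupling \cite{Rez91}.
For other systems, Fritz \cite{Fritz04} proposed to speed up the symmetric part of the dynamics by a factor $\sqrt N\ll\sigma_N\ll N$ and to apply compensated compactness to mesoscopic block averages.
This has led to the Leroux system \cite{FT04}, to a scalar balance law with strong relaxation at the boundary \cite{XZ24}, and, for the anharmonic chain, to the isothermal $p$-system \cite{Fritz11,MO18}.
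Compensated compactness relies on a large family of Lax entropies, which the Euler system with three conservation laws does not have.
For this reason, the noise in \cite{Fritz11,MO18} is a thermostat that destroys the conservation of energy.
Even then, the method only shows that the limit points are weak solutions.
For the energy-conserving chain, the passage through shocks has remained open, with or without an accelerated noise.
Small perturbations of equilibrium, too, have been treated only in the smooth regime \cite{XZ23}.

In this article we solve the problem for an accelerated noise and data of small variation.
The oscillators interact through a uniformly convex potential with bounded second derivative.
At a rate of order $\sigma_N$, three consecutive oscillators collide: their state is sampled afresh, conditionally on their total length, momentum and energy.
Theorem \ref{thm:main} states that, if $N^{11/12}\le\sigma_N\ll N$, the empirical fields converge to the vanishing viscosity solution of
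\begin{equation}\label{eq:euler}
\partial_t\mathfrak r=\partial_x\mathfrak p,\qquad
\partial_t\mathfrak p=\partial_x\tau,\qquad
\partial_t\mathfrak e=\partial_x(\mathfrak p\tau),\qquad
\tau=\tau\big(\mathfrak r,\mathfrak e-\tfrac12\mathfrak p^2\big),
\end{equation}
where $\tau$ is the equilibrium tension.
The whole sequence converges, and no genuine nonlinearity is required.
Theorem \ref{thm:layer} shows in addition that the chain follows the viscous equation inside the shock layers.
To our knowledge, this is the first derivation of the full Euler system with shocks from a Hamiltonian chain with conservative noise.

The proof has two steps.
The first takes its key idea from the work of Xu and Zhao \cite{XZ24}, who build on \cite{Fritz04,FT04}.
Thanks to the microscopic viscosity, the entropy bound makes the Dirichlet form so small that the mesoscopic block average solves a viscous conservation law, up to errors that can be estimated one by one.
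We show that for the chain these errors are polynomially small in $N$.
In \cite{XZ24} such estimates are inserted in the production of Lax entropies.
In our second step, they are inserted instead in the stability theorem of Bianchini and Bressan \cite{BB05}, which holds for any number of equations.
The block average has large variation, so that theorem does not apply to it.
We construct a nearby trajectory of small variation, which absorbs the errors after the heat kernel has smoothed them.

Our collisions are modeled on those of \cite{KMP82}, and conservative noises on three sites appear in \cite{BBO09}.
We need a spectral gap for them.
Gaps for related dynamics are proved in \cite{Caputo08} and, for nearly harmonic potentials, in \cite{OS13}.
We obtain a polynomial bound for all our potentials from Bochner's formula on the energy surface; a discrete Bochner identity is used for other jump dynamics in \cite{BCDP06}.
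The bound on the second moment of the energy adapts the classical $H_{-1}$ estimate for gradient systems \cite[Chapter 5]{KL99}.
Summing local errors along a Lipschitz semigroup is a standard device for conservation laws \cite[Chapter 2]{Bressan00}.

\section{Model and Results}

\subsection{Model}
Fix $V\in\mathcal C^\infty(\R)$ such that
\begin{equation}\label{eq:V}
V(0)=V'(0)=0,\qquad 0<\inf V''\le\sup V''<\infty.
\end{equation}
An example is $V(r)=r^2/2+\alpha(1-\cos r)$ with $|\alpha|<1$.
A configuration is $\omega=(\omega_i)_{i\in\Z_N}$, where $\Z_N=\Z/N\Z$ and $\omega_i=(r_i,p_i)\in\R^2$ consists of a stretch and a momentum.
Set
\[
e_i=e(\omega_i):=\tfrac12p_i^2+V(r_i),\qquad w_i:=(r_i,p_i,e_i),\qquad \Ecal:=\sum_ie_i.
\]
The Hamiltonian dynamics is generated by
\[
\Acal=\sum_i\Big[(p_i-p_{i-1})\partial_{r_i}+\big(V'(r_{i+1})-V'(r_i)\big)\partial_{p_i}\Big].
\]
It satisfies $\Acal w_i=j_{i-1}-j_i$, with the current $j_i:=-\big(p_i,V'(r_{i+1}),p_iV'(r_{i+1})\big)$.
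By \eqref{eq:V}, $e_i$ is comparable to $|\omega_i|^2$, and
\begin{equation}\label{eq:growth}
|w_i|\le C(1+e_i),\qquad |j_i|\le C(1+e_i+e_{i+1}),\qquad |p_iV'(r_{i+1})|\le C(e_i+e_{i+1}).
\end{equation}

Let $\Ucal:=\{u=(\mathfrak r,\mathfrak p,\mathfrak e);\,\mathfrak e>e(\mathfrak r,\mathfrak p)\}$.
For $n\ge3$ and $u\in\Ucal$, the \emph{microcanonical measure} $m_{n,u}$ is the probability measure on $(\R^2)^n$ proportional to $\delta(w_1+\dots+w_n-nu)\,d\omega$.
For $u\in\partial\Ucal$, it is the point mass at the configuration with all $w_i=u$.
Given a set $B$ of $n$ sites, let $\Pi_B$ integrate the variables in $B$ against $m_{n,u}$, where $u=n^{-1}\sum_{i\in B}w_i$.
The collisions are generated by
\[
\Scal=\sum_i(\Pi_{B_i}-I),\qquad B_i:=\{i-1,i,i+1\}.
\]
As $m_{3,u}$ is exchangeable,
\begin{equation}\label{eq:Sw}
\Scal w_i=\tfrac13\big(w_{i-2}+2w_{i-1}-6w_i+2w_{i+1}+w_{i+2}\big).
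\end{equation}
We consider the Markov process generated by
\[
L_N=N\Big(\Acal+\frac{\sigma_N}2\Scal\Big).
\]
It conserves $\sum_iw_i$. It is well defined because the Hamiltonian vector field is Lipschitz and the jump rates are bounded.

\subsection{The Euler system with data of small variation}
For $\beta>0$ and $\tau,\mathfrak p\in\R$, consider the probability measure on $\R^2$ proportional to $\exp\{-\beta(e(r,p)-\tau r-\mathfrak pp)\}\,drdp$.
These measures form a regular exponential family, so the mean of $(r,p,e)$ is a smooth coordinate on it, with range $\Ucal$.
We write $\nu_u$ for the measure with mean $u$.
The product $\nu_u^{\otimes N}$ is invariant for $\Acal$, and each $\Pi_B$ is a conditional expectation with respect to it.
The parameter $\tau$ equals $\nu_u(V')$ and depends only on $\mathfrak r$ and $\mathfrak u:=\mathfrak e-\mathfrak p^2/2$.
The mean current is $F(u):=-(\mathfrak p,\tau,\mathfrak p\tau)$, and \eqref{eq:euler} reads $\partial_tu+\partial_xF(u)=0$.

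The eigenvalues of $DF$ are $0$ and $\pm(\partial_{\mathfrak r}\tau+\tau\partial_{\mathfrak u}\tau)^{1/2}$.
The thermodynamic entropy $\mathfrak s(u)$ has gradient $\beta(-\tau,-\mathfrak p,1)$ and a negative definite Hessian.
At $\mathfrak p=0$, the Hessian in the direction $(1,0,\tau)$ equals $-\beta(\partial_{\mathfrak r}\tau+\tau\partial_{\mathfrak u}\tau)$.
Hence \eqref{eq:euler} is strictly hyperbolic.
Its physical solution is selected by letting $\eps\to0$ in
\begin{equation}\label{eq:visc}
\partial_tu^\eps+\partial_xF(u^\eps)=\eps\partial_x^2u^\eps.
\end{equation}
We use the following case of \cite[Theorem 1]{BB05}.

\begin{theorem}[Bianchini--Bressan]\label{thm:BB}
For each $\bar u\in\Ucal$ there are $\delta_0,C_0>0$ with the following properties.
If $v_0:\R\to\R^3$ satisfies $v_0(-\infty)=\bar u$ and $\TV(v_0)<\delta_0$, then for every $\eps>0$, \eqref{eq:visc} has a unique global solution $v^\eps$ with datum $v_0$.
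For two such data $v_0$, $\tilde v_0$ and all $t\ge0$,
\[
\TV(v^\eps(t))\le C_0\TV(v_0),\qquad \|v^\eps(t)-\tilde v^\eps(t)\|_{L^1(\R)}\le C_0\|v_0-\tilde v_0\|_{L^1(\R)}.
\]
As $\eps\to0$, $v^\eps(t)$ converges in $L^1_{\rm loc}$ to $v(t)$, where $v$ is a weak solution of \eqref{eq:euler} that satisfies Liu's admissibility condition and $\|v(t)-v(t')\|_{L^1(\R)}\le C_0|t-t'|$.
\end{theorem}

From now on we fix $\bar u\in\Ucal$ and $T>0$.
For a periodic function $v$ of any period, put
\[
[v]:=|\text{mean of }v-\bar u|+\text{variation of $v$ over one period}.
\]
Note that $\|v-\bar u\|_\infty\le[v]$.
Functions of bounded variation are taken right-continuous.
Let $\T=\R/\Z$.
The next statement is deduced from Theorem \ref{thm:BB} in Section \ref{sec:periodic}.

\begin{proposition}\label{prop:pde}
There are $\delta,b>0$ such that the following holds for every $u_0:\T\to\R^3$ with $[u_0]\le\delta$.
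For small $\eps$, \eqref{eq:visc} has a solution $u^\eps$ on $[0,T]\times\T$ with datum $u_0$, and $u^\eps\to u$ in $L^1([0,T]\times\T)$.
On $[0,T]\times[0,1]$, $u$ coincides with the limit in Theorem \ref{thm:BB} for the datum equal to $u_0$ on $[-b,1+b)$ and to $\bar u$ elsewhere.
\end{proposition}

We call $u$ the \emph{vanishing viscosity solution} of \eqref{eq:euler}.
Since $\mathfrak s$ is concave and $\nabla\mathfrak s\,DF=0$, it obeys the second law $\partial_t\mathfrak s(u)\ge0$ in the sense of distributions.

\subsection{Hydrodynamic limit}
Let $\P_{\mu_N}$ and $\E_{\mu_N}$ be the law and the expectation of the process started from the local Gibbs measure $\mu_N:=\bigotimes_i\nu_{u_0(i/N)}$.
We assume that
\begin{equation}\label{eq:sigma}
\sigma_N\ge N^{11/12},\qquad\lim_{N\to\infty}N^{-1}\sigma_N=0.
\end{equation}

\begin{theorem}\label{thm:main}
Assume \eqref{eq:V} and \eqref{eq:sigma}.
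There is $\delta=\delta(V,\bar u,T)>0$ such that, if $[u_0]\le\delta$, then for all $\psi\in\mathcal C(\T)$ and $\gamma>0$,
\[
\lim_{N\to\infty}\P_{\mu_N}\left\{\sup_{t\in[0,T]}\bigg|\frac1N\sum_{i\in\Z_N}\psi\left(\tfrac iN\right)w_i(t)-\int_\T\psi(x)u(t,x)\,dx\bigg|>\gamma\right\}=0,
\]
where $u$ is the vanishing viscosity solution of \eqref{eq:euler} with datum $u_0$.
\end{theorem}

This follows from a finer result on the block average
\[
u^N(t,x):=\frac1K\sum_{Nx<i\le Nx+K}w_i(t),\qquad K:=\lfloor N^{3/7}\rfloor.
\]

\begin{theorem}\label{thm:layer}
Under the assumptions of Theorem \ref{thm:main}, with $\eps_N:=\sigma_N/N$,
\[
\lim_{N\to\infty}\frac1{\eps_N}\int_0^T\!\!\int_\T\big|u^N-u^{\eps_N}\big|\,dxdt=0\quad\text{in $\P_{\mu_N}$-probability}.
\]
\end{theorem}

A viscous shock has width of order $\eps_N$, so the error is small compared with the $L^1$ size of a shock layer.

\begin{remark}
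The dependence of $\delta$ on $T$ comes from waves that travel around the ring.
Solutions on the line are reached for arbitrarily long times with a fixed bound on the variation.
Indeed, let $v$ be the solution in Theorem \ref{thm:BB} with $\TV(v_0)\le\delta(V,\bar u,1)/3$.
For $R>0$, let $u_0$ be the periodic extension of $v_0(R\,\cdot)$ from $[-\frac12,\frac12)$.
Theorem \ref{thm:main} applies to $u_0$ with $T=1$.
By finite speed of propagation, $u(t,x)=v(Rt,Rx)$ for $|x|\le\frac14$ and $t\le t_0$, where $t_0>0$ does not depend on $R$.
In particular, all small Riemann problems are covered.
\end{remark}

\subsection{Discussion on the noise}
As in \cite{Fritz11,MO18}, the noise acts on stretches as well as momenta, and its intensity diverges.
We use it in two ways.
It keeps the chain in local equilibrium within the shock layers, and by \eqref{eq:Sw} it gives all three fields the same diffusivity, as Theorem \ref{thm:BB} requires.
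A Gronwall argument for \eqref{eq:visc} would lose a factor $e^{C/\eps_N}$, which confines it to $\sigma_N$ of order $N/\log N$ or more.
Our range \eqref{eq:sigma} is polynomial, but narrower than the range $\sqrt N\ll\sigma_N\ll N$ of the isothermal theory.
We do not treat noise of bounded intensity, nor data of large variation.

\section{Outline of the proof}

We work in the coordinates in which the viscosity equals one.
Write $\sigma=\sigma_N$ and
\[
\Lambda:=N/\sigma,\qquad a:=1/\sigma,\qquad (s,y):=(\Lambda t,\Lambda x)\in Q:=[0,T\Lambda]\times\T_\Lambda,\qquad\T_\Lambda:=\R/\Lambda\Z.
\]
The lattice spacing is now $a$, and the generator in the time $s$ is $\sigma\Acal+\frac12\sigma^2\Scal$.
By \eqref{eq:sigma}, $\Lambda\to\infty$ and $\Lambda\le N^{1/12}$.
Set $U(s,y):=u^N(t,x)$ and $v_0(y):=u_0(x)$.
We write $\|\cdot\|_1$ for the norm of $L^1(\T_\Lambda)$ and $\|\cdot\|_Q$ for that of $L^1(Q)$.

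Fix $\varrho>0$ such that the closed ball $\Kcal$ with center $\bar u$ and radius $2\varrho$ lies in $\Ucal$.
Let $\Kcal_0$ be the concentric closed ball of radius $\varrho$. We always take $\delta\le\varrho$.
Choose $\tilde F\in\mathcal C_c^\infty(\R^3;\R^3)$ equal to $F$ on $\Kcal$.
Let $G_s$ be the kernel of $e^{s\partial_y^2}$.
Since $\tilde F$ is Lipschitz, the equation
\begin{equation}\label{eq:mild}
S_sv=G_s*v-\int_0^s\partial_yG_{s-s'}*\tilde F(S_{s'}v)\,ds'
\end{equation}
defines a semigroup on bounded functions on $\R$.
Constants $c,C>0$ depend only on $V$, $\bar u$, $\varrho$, $\tilde F$ and $T$.

\begin{definition}\label{def:approx}
Fix $C_*\ge1$.
A function $U\in L^1(Q)$ is an $\eta$-approximate solution with datum $v_0$ if there are $J,z\in L^1(Q;\R^3)$ and $\rho\in L^1(Q;\R_+)$ such that $\|z\|_Q+\|\rho\|_Q\le\eta$ and, almost everywhere on $Q$,
\begin{align}
&U(s)=G_s*v_0-\int_0^s\partial_yG_{s-s'}*J(s')\,ds'+z(s),\label{eq:ap1}\\
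&|J-F(w)|\le C_*|U-w|+\rho,\qquad\forall\,w\in\Kcal_0.\label{eq:ap2}
\end{align}
\end{definition}

Neither $U$ nor $J$ is required to be bounded.
The two steps of the proof are the following propositions.

\begin{proposition}\label{prop:approx}
There is $C_*=C_*(V,\bar u,\varrho)$ such that the block average $U$ is almost surely an $\eta_N$-approximate solution with datum $v_0$, where $\E_{\mu_N}[\eta_N]\le CN^{-1/168}$.
\end{proposition}

\begin{proposition}\label{prop:stab}
Given $C_*$, there are $\delta,C>0$ such that the following holds for all large $\Lambda$.
If $[v_0]\le\delta$ and $U$ is an $\eta$-approximate solution with datum $v_0$ and $\eta\le\delta$, then
\[
\int_0^{T\Lambda}\|U(s)-S_sv_0\|_1\,ds\le C\Lambda\big(\eta+\Lambda e^{-\Lambda}\big).
\]
\end{proposition}

Section \ref{sec:apriori} contains two a priori estimates.
Proposition \ref{prop:approx} is proved in Section \ref{sec:block}, and Proposition \ref{prop:stab} in Section \ref{sec:stab}.
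The theorems follow quickly from them.

\begin{proof}[Proof of Theorems \ref{thm:main} and \ref{thm:layer}]
By construction (see Section \ref{sec:periodic}), $u^{\eps_N}(t,x)=S_sv_0(y)$.
On the event $\{\eta_N\le\delta\}$, whose probability tends to one, Proposition \ref{prop:stab} gives
\[
\int_0^T\!\!\int_\T|u^N-u^{\eps_N}|\,dxdt\le C\Lambda^{-1}\big(\eta_N+\Lambda e^{-\Lambda}\big).
\]
As $\eps_N=\Lambda^{-1}$, this proves Theorem \ref{thm:layer}.

By \eqref{eq:growth} and $\E_{\mu_N}[\Ecal]\le CN$, it is enough to prove Theorem \ref{thm:main} for smooth $\psi$.
Let $X_N(t)=N^{-1}\sum_i\psi(i/N)w_i(t)$ and $X(t)=\int\psi\,u(t)\,dx$.
We have $|X_N-\int\psi\,u^Ndx|\le C_\psi KN^{-1}(1+\Ecal/N)$.
Theorem \ref{thm:layer} and Proposition \ref{prop:pde} thus show that $\int_0^T|X_N-X|\,dt\to0$ in probability.
Summation by parts gives $|L_NX_N|\le C_\psi(1+\Ecal/N)$.
By Doob's inequality and Lemma \ref{lem:moment} below, the martingale part $M_N$ of $X_N$ satisfies
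\[
\E_{\mu_N}\Big[\sup_{t\le T}|M_N(t)|^2\Big]\le\frac{C_\psi\sigma}{N^3}\,\E_{\mu_N}\bigg[\int_0^T\sum_i(1+e_i^2)\,dt\bigg]\le\frac{C_\psi}N.
\]
Since $X$ is Lipschitz, averaging over a time interval of length $h\le T$ yields
\[
\sup_{t\le T}|X_N-X|\le\frac1h\int_0^T|X_N-X|\,dt+C_\psi h\Big(1+\frac{\Ecal}N\Big)+2\sup_{t\le T}|M_N|.
\]
Let $N\to\infty$ and then $h\to0$.
\end{proof}

We end this section with a description of $m_{n,u}$ for $u=(\bar\omega,\mathfrak e)\in\Ucal$, $\bar\omega\in\R^2$.
Write $\omega_i=\bar\omega+\xi_i$, where $\xi$ belongs to $Y:=\{\xi\in(\R^2)^n;\,\sum_i\xi_i=0\}$, and define on $Y$
\[
H(\xi):=\sum_ie(\bar\omega+\xi_i)-ne(\bar\omega).
\]
Then $H(0)=0$, $\nabla H(0)=0$ and $cI\le\nabla^2H\le CI$, uniformly in $n$ and $u$. Consequently,
\begin{equation}\label{eq:H}
c|\xi|^2\le H(\xi)\le C|\xi|^2,\qquad c|\xi|^2\le\xi\cdot\nabla H(\xi),\qquad|\nabla H(\xi)|\le C|\xi|.
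\end{equation}
The measure $m_{n,u}$ is proportional to $|\nabla H|^{-1}d\mathrm{vol}$ on the surface $\{H=E\}$, where $E=n(\mathfrak e-e(\bar\omega))$.

\section{A priori estimates}\label{sec:apriori}

\subsection{Dirichlet form}
Let $\nu=\nu_{\bar u}^{\otimes N}$, and let $f_s$ be the density with respect to $\nu$ of the law of the process at time $s$.
Define
\[
D_i(s):=\big\|\sqrt{f_s}-\Pi_{B_i}\sqrt{f_s}\big\|_{L^2(\nu)}^2.
\]

\begin{lemma}\label{lem:dirichlet}
We have $\int_0^\infty\sum_iD_i(s)\,ds\le CN\sigma^{-2}$.
\end{lemma}

\begin{proof}
Since $u_0$ takes values in $\Kcal$, $\int f_0\log f_0\,d\nu\le CN$.
The Hamiltonian flow preserves $\nu$, and hence the entropy.
From $x\log(x'/x)\le2\sqrt x(\sqrt{x'}-\sqrt x)$ and the fact that $\Pi_{B_i}$ is an orthogonal projection,
\[
\frac d{ds}\int f_s\log f_s\,d\nu=\frac{\sigma^2}2\int f_s\,\Scal\log f_s\,d\nu\le-\sigma^2\sum_iD_i(s).
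\]
The differentiation is legitimate when $f_0$ lies between two positive constants: after conjugation by the flow, $f_s$ solves a linear equation with bounded generator and stays between these constants.
The integrated inequality extends to our $f_0$ by truncation, since $D_i(s)$ is continuous in $f_0\in L^1(\nu)$.
The entropy is nonnegative, so the lemma follows.
\end{proof}

\subsection{Second moment of the energy}
The entropy bound does not prevent the energy from concentrating on a few sites.
The next lemma provides the control needed for the martingale terms.

\begin{lemma}\label{lem:moment}
We have $\E_{\mu_N}\big[\int_0^{T\Lambda}\sum_ie_i^2(s)\,ds\big]\le CN\Lambda^2$.
\end{lemma}

\begin{proof}
Let $q$ be the $N$-periodic function with $q(n)=|n|-n^2/N$ for $|n|\le N$, and let
\[
\Phi:=\sum_{i,k}q(i-k)e_ie_k.
\]
Then $0\le\Phi\le N\Ecal^2$.
Since $|q(n+1)-q(n)|\le1$, summation by parts and \eqref{eq:growth} give $|\Acal\Phi|\le C\Ecal^2$.

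Recall that $q(0)=0$ and that $m_{3,u}$ is exchangeable.
Separating the pairs $(i,k)$ that lie in the colliding triple from the others, we find
\[
\Scal\Phi=\big(4q(1)+2q(2)\big)\sum_i\Pi_{B_i}(e_ie_{i+1})+\sum_{i\ne k}\Gamma(i-k)e_ie_k,
\]
where, for $1\le|n|\le N/2$,
\[
\Gamma(n)=-(3-|n|)_+\,q(n)+2\sum_{l:\,n\in B_l,\,0\notin B_l}\bigg(\frac13\sum_{k\in B_l}q(k)-q(n)\bigg).
\]
The part $|n|$ of $q$ contributes nothing to $\Gamma$.
Indeed, its contribution is $-2+2\cdot1$ for $|n|=1$, it is $-2+2(0+1)$ for $|n|=2$, and it is $2(-1+0+1)$ for $|n|\ge3$.
The part $-n^2/N$ contributes $-8/N$ for $|n|\ge3$ and $O(1/N)$ otherwise.
By Lemma \ref{lem:triple}, $\Pi_{B_i}(e_ie_{i+1})\ge ce_i^2$. Therefore,
\[
\Scal\Phi\ge c\sum_ie_i^2-CN^{-1}\Ecal^2.
\]
The energy $\Ecal$ is conserved and $\E_{\mu_N}[\Ecal^2]\le CN^2$.
Dynkin's formula now gives
\[
c\sigma^2\,\E_{\mu_N}\bigg[\int_0^{T\Lambda}\sum_ie_i^2\,ds\bigg]\le C\Big(N+T\Lambda\sigma+T\Lambda\frac{\sigma^2}N\Big)N^2\le CN^3,
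\]
and $N^3\sigma^{-2}=N\Lambda^2$.
\end{proof}

\section{Block estimates}\label{sec:block}

\subsection{Spectral gap}

\begin{lemma}\label{lem:gap}
For all $n\ge3$, $u\in\Ucal$ and $g\in L^2(m_{n,u})$,
\[
\operatorname{Var}_{m_{n,u}}(g)\le Cn^3\mathcal D(g),\qquad\mathcal D(g):=\sum_{i=2}^{n-1}\|g-\Pi_{B_i}g\|_{L^2(m_{n,u})}^2,
\]
where $C$ depends only on $V$.
\end{lemma}

\begin{proof}
Write $m=m_{n,u}$ and $\|\cdot\|$ for the norm of $L^2(m)$.
Under $m$, $\Pi_B$ is the conditional expectation given the sites outside $B$.
By density we may take $g$ smooth.
Replacing $H$ by $E^{-1}H(\sqrt E\,\cdot)$ keeps the bounds on $\nabla^2H$, so we may also take $E=1$.

By \eqref{eq:H}, on $\Sigma:=\{H=1\}$ both $|\nabla H|$ and the principal curvatures lie between two positive constants.
The dimension of $\Sigma$ is $2n-3$, so by the Gauss equation its Ricci curvature is at least $cn$.
Let $W=g-m(g)$.
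The function $W/|\nabla H|$ has zero integral with respect to the volume, hence there is a smooth $\phi$ with $\Delta_\Sigma\phi=W/|\nabla H|$.
Put $Z=\nabla_\Sigma\phi$.
Bochner's formula reads
\[
\int_\Sigma\Big(|\nabla_\Sigma^2\phi|^2+\operatorname{Ric}(Z,Z)\Big)d\mathrm{vol}=\int_\Sigma(\Delta_\Sigma\phi)^2d\mathrm{vol}.
\]
The density of $m$ is constant up to bounded factors, so
\begin{equation}\label{eq:bochner}
\int\Big(|\nabla_\Sigma^2\phi|^2+n|Z|^2\Big)dm\le C\|W\|^2.
\end{equation}

We use $Z$ to split $W$ into terms attached to triples of sites.
Let $\alpha$ run over the $2n-2$ coordinates of the sites $2,\dots,n$.
Let $\mathbf e_\alpha\in Y$ have entry $1$ at $\alpha$, entry $-1$ at the corresponding coordinate of site $1$, and zeros elsewhere.
Every $\xi\in Y$ equals $\sum_\alpha\xi_\alpha\mathbf e_\alpha$, where the $\xi_\alpha$ are its Cartesian coordinates.
The vector field
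\[
X_{\alpha\alpha'}:=(\mathbf e_\alpha\cdot\nabla H)\,\mathbf e_{\alpha'}-(\mathbf e_{\alpha'}\cdot\nabla H)\,\mathbf e_\alpha
\]
is divergence-free on $Y$ and conserves $H$, so it is divergence-free with respect to $m$.
It moves only the sites of some triple $B(\alpha,\alpha')$ that contains site $1$.
With $\mathbf n=\nabla H/|\nabla H|$,
\[
\sum_{\alpha,\alpha'}\mathbf n_\alpha Z_{\alpha'}X_{\alpha\alpha'}=(\mathbf n\cdot\nabla H)Z-(Z\cdot\nabla H)\mathbf n=|\nabla H|Z.
\]
The divergence of the right-hand side with respect to $m$ is $|\nabla H|\Delta_\Sigma\phi=W$. Therefore,
\[
W=\sum_{\alpha,\alpha'}W_{\alpha\alpha'},\qquad W_{\alpha\alpha'}:=X_{\alpha\alpha'}(\mathbf n_\alpha Z_{\alpha'}),
\]
where $X_{\alpha\alpha'}$ acts as a derivation.
Integration by parts against functions of the sites outside $B(\alpha,\alpha')$ shows that $\Pi_{B(\alpha,\alpha')}W_{\alpha\alpha'}=0$.
The curvature bound gives $|\nabla_\Sigma\mathbf n_\alpha|\le C$ and $\sum_\alpha|\nabla_\Sigma Z_\alpha|^2\le|\nabla^2_\Sigma\phi|^2+C|Z|^2$.
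As $|X_{\alpha\alpha'}|\le C$,
\[
\sum_{\alpha,\alpha'}W_{\alpha\alpha'}^2\le C\sum_{\alpha,\alpha'}\Big(Z_{\alpha'}^2+\mathbf n_\alpha^2|\nabla_\Sigma Z_{\alpha'}|^2\Big)\le C\Big(n|Z|^2+|\nabla_\Sigma^2\phi|^2\Big).
\]
By \eqref{eq:bochner} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:meanfield}
\|W\|^2=\sum_{\alpha,\alpha'}\int\big(g-\Pi_{B(\alpha,\alpha')}g\big)W_{\alpha\alpha'}\,dm\le Cn\|W\|\max_B\|g-\Pi_Bg\|,
\end{equation}
where the maximum is over the triples containing site $1$.

It remains to pass to consecutive triples.
If $\pi$ exchanges two neighboring sites of $B_i$, then $\Pi_{B_i}g$ is invariant under $\pi$, so $\|g\circ\pi-g\|\le2\|g-\Pi_{B_i}g\|$.
Any $B$ in \eqref{eq:meanfield} is brought to $B_2=\{1,2,3\}$ by a product of such exchanges that uses each bond at most twice.
Hence there is a permutation $\pi$ with $\|g\circ\pi-g\|^2\le Cn\mathcal D(g)$ and
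\[
\|g-\Pi_Bg\|=\|(I-\Pi_{B_2})(g\circ\pi)\|\le\|g\circ\pi-g\|+\|g-\Pi_{B_2}g\|\le C\sqrt{n\mathcal D(g)}.
\]
Together with \eqref{eq:meanfield}, this proves the lemma.
\end{proof}

\subsection{One-block estimate}
Let $B(y)=\{i;\,\sigma y<i\le\sigma y+K\}$, so that $U=K^{-1}\sum_{i\in B(y)}w_i$. Define
\[
J_0:=\frac1K\sum_{i:\,i,i+1\in B(y)}j_i,\qquad\rho_0:=|J_0-F(U)|\,\mathbf 1\{U\in\Kcal\}.
\]

\begin{lemma}\label{lem:oneblock}
We have $\E_{\mu_N}\|\rho_0\|_Q\le C\big(\Lambda^2K^{-1/2}+\Lambda^3K^4N^{-2}\big)$.
\end{lemma}

\begin{proof}
Fix $(s,y)$ and write $B=B(y)$, $g=\sqrt{f_s}$.
By \eqref{eq:growth}, $|J_0|\le C(1+|U|)$, so $\rho_0\le C$.
By Lemma \ref{lem:ensembles}, $\Pi_B\rho_0\le CK^{-1/2}$.
We apply Lemma \ref{lem:gap} conditionally on $U$ and on the sites outside $B$, and get
\[
\int\rho_0g^2d\nu\le2\int(\Pi_B\rho_0)(\Pi_Bg)^2d\nu+C\|g-\Pi_Bg\|_{L^2(\nu)}^2\le\frac C{\sqrt K}+CK^3\sum_{i\in B}D_i(s).
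\]
Each site belongs to $B(y)$ for a set of $y$ of length $Ka$.
Integrating over $Q$ and using Lemma \ref{lem:dirichlet}, we obtain the bound $C\Lambda^2K^{-1/2}+CK^4N\sigma^{-3}$, and $N\sigma^{-3}=\Lambda^3N^{-2}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:approx}}
Let $\kappa$ be the $\Lambda$-periodic extension of $K^{-1}\mathbf 1_{[-Ka,0)}$.
Then $U(y)=\sum_i\kappa(y-ia)w_i$.
Define $J_1(y):=\sum_i\kappa(y-ia)j_i$ and $J:=\sigma\mathbf 1_{[0,a]}*J_1$. We have
\[
\sigma\Acal U(y)=\sigma\big(J_1(y-a)-J_1(y)\big)=-\partial_yJ(y).
\]
Let $\chi_l(y)=l^{-2}(l-|y|)_+$, and put $\theta=\frac13\chi_a+\frac23\chi_{2a}$.
Then $\theta$ is an even probability density on $[-2a,2a]$, and \eqref{eq:Sw} gives $\frac12\sigma^2\Scal U=\partial_y^2(\theta*U)$.
Let $M_i$ be the martingale part of $w_i$.
By variation of constants, \eqref{eq:ap1} holds with $z=z_0+z_1+z_2$, where
\begin{align*}
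z_0(s)&=G_s*\big(U(0)-v_0\big),\\
z_1(s)&=\int_0^s\big(\theta*\partial_yG_{s-s'}-\partial_yG_{s-s'}\big)*\partial_yU(s')\,ds',\\
z_2(s,y)&=\sum_i\int_0^s(G_{s-s'}*\kappa)(y-ia)\,dM_i(s').
\end{align*}
Here $\partial_yU$ is a measure of total mass at most $2K^{-1}\sum_i|w_i|\le CK^{-1}(N+\Ecal)$.

\smallskip\noindent\emph{The flux.}
Set $\rho:=\rho_0+|J-J_0|$ and let $w\in\Kcal_0$.
If $U\in\Kcal$, then $|J_0-F(w)|\le\rho_0+C|U-w|$.
Otherwise $|U-w|\ge\varrho$, and $|J_0-F(w)|\le C(1+|U|)\le C|U-w|$.
This proves \eqref{eq:ap2}.
Moreover,
\[
\|J-J_0\|_1\le a\TV(J_1)+\|J_1-J_0\|_1\le\frac{3a}K\sum_i|j_i|,
\]
so $\E_{\mu_N}\|J-J_0\|_Q\le C\Lambda^2K^{-1}$.

\smallskip\noindent\emph{The terms $z_0$ and $z_1$.}
Under $\mu_N$, the $w_i$ are independent, with means $v_0(ia)$ and bounded variances.
Hence $\E_{\mu_N}\|U(0)-v_0\|_1\le C\Lambda K^{-1/2}+CKa$, and
\[
\E_{\mu_N}\|z_0\|_Q\le C\big(\Lambda^2K^{-1/2}+\Lambda^2KN^{-1}\big).
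\]
Since $\theta$ is even, $\|\theta*\partial_yG_s-\partial_yG_s\|_{L^1(\R)}\le C\min\{s^{-1/2},a^2s^{-3/2}\}$.
The integral of this bound over $s>0$ is $Ca$.
Thus $\|z_1(s)\|_1\le CaK^{-1}(N+\Ecal)$, and $\E_{\mu_N}\|z_1\|_Q\le C\Lambda^2K^{-1}$.

\smallskip\noindent\emph{The term $z_2$.}
A collision in $B_i$ occurs at rate $\sigma^2/2$ and conserves $\sum_{k\in B_i}w_k$.
By \eqref{eq:growth}, it changes a sum $\sum_k\varphi_kw_k$ by at most
\[
C\big(|\varphi_{i+1}-\varphi_i|+|\varphi_i-\varphi_{i-1}|\big)(1+e_{i-1}+e_i+e_{i+1}).
\]
We apply the It\^o isometry for each $y$ and integrate over $y$.
Using $\|\varphi(\cdot+a)-\varphi\|_{L^2}\le a\|\partial_y\varphi\|_{L^2}$ and $\sigma a=1$, we obtain
\[
\E_{\mu_N}\|z_2(s)\|_{L^2(\T_\Lambda)}^2\le C\int_0^s\|\partial_yG_{s-s'}*\kappa\|_{L^2(\T_\Lambda)}^2\,\E_{\mu_N}\Big[\sum_i\big(1+e_i^2(s')\big)\Big]ds'.
\]
The energy identity for the heat equation gives
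\[
\int_0^\infty\|\partial_yG_s*\kappa\|_{L^2(\T_\Lambda)}^2\,ds\le\tfrac12\|\kappa\|_{L^2(\T_\Lambda)}^2=\frac a{2K}.
\]
By Lemma \ref{lem:moment}, $\E_{\mu_N}\|z_2\|_{L^2(Q)}^2\le CaK^{-1}N\Lambda^2=C\Lambda^3K^{-1}$.
As $Q$ has area $T\Lambda^2$, it follows that $\E_{\mu_N}\|z_2\|_Q\le C\Lambda^{5/2}K^{-1/2}$.

\smallskip
Let $\eta_N:=\|z\|_Q+\|\rho\|_Q$.
The estimates above and Lemma \ref{lem:oneblock} add up to
\[
\E_{\mu_N}[\eta_N]\le C\left(\frac{\Lambda^{5/2}}{K^{1/2}}+\frac{\Lambda^3K^4}{N^2}+\frac{\Lambda^2K}N\right).
\]
For $\Lambda\le N^{1/12}$ and $K=\lfloor N^{3/7}\rfloor$, the three terms are $O(N^{-1/168})$, $O(N^{-1/28})$ and $O(N^{-17/42})$.
\qed

\section{Stability of approximate solutions}\label{sec:stab}

This section is deterministic.
We use the singular Gronwall inequality \cite[Section 7.1]{Henry81}: if $\varphi\ge0$ is integrable on $(0,1]$ and
\[
\varphi(s)\le A+Bs^{-1/2}+C\int_0^s(s-s')^{-1/2}\varphi(s')\,ds',
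\]
then $\varphi(s)\le C'(A+Bs^{-1/2})$ on $(0,1]$, with $C'$ depending only on $C$.

\subsection{The periodic semigroup}\label{sec:periodic}

\begin{lemma}\label{lem:smooth}
Let $\Lambda\ge1$. For bounded $v$, $v'$ on $\T_\Lambda$ and $0<s\le1$,
\[
[S_sv]\le C\big([v']+s^{-1/2}\|v-v'\|_1\big).
\]
\end{lemma}

\begin{proof}
The mean is conserved by $S_s$, and the means of $v$ and $v'$ differ by at most $\|v-v'\|_1$.
The solution of \eqref{eq:mild} is smooth for $s>0$, with $\|\partial_yS_sv\|_\infty=O(s^{-1/2})$.
Since $\|\partial_yG_s\|_{L^1(\R)}\le s^{-1/2}$, differentiating \eqref{eq:mild} gives
\[
\TV(S_sv)\le\TV(v')+s^{-1/2}\|v-v'\|_1+C\int_0^s(s-s')^{-1/2}\TV(S_{s'}v)\,ds'.
\]
We conclude by Gronwall's inequality.
\end{proof}

\begin{lemma}\label{lem:periodic}
There is $\delta_1>0$ such that the following holds for all large $\Lambda$.
If $v$, $v'$ are functions on $\T_\Lambda$ with $[v],[v']\le\delta_1$ and $0\le s\le T\Lambda$, then $S_sv$ takes values in $\Kcal_0$, and
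\begin{equation}\label{eq:periodic}
[S_sv]\le C\big([v]+e^{-\Lambda}\big),\qquad\|S_sv-S_sv'\|_1\le C\big(\|v-v'\|_1+e^{-\Lambda}\big).
\end{equation}
\end{lemma}

\begin{proof}
For bounded $d$ on $\R$, let $\|d\|_*=\sup_y|d(y)|\exp\{-\operatorname{dist}(y,[0,\Lambda])\}$.
For $0<s\le1$, we have $\|G_s*d\|_*\le C\|d\|_*$ and $\|\partial_yG_s*d\|_*\le Cs^{-1/2}\|d\|_*$.
Apply Gronwall's inequality to \eqref{eq:mild} on successive unit intervals.
This gives $c_1>0$, depending only on $\tilde F$, such that
\begin{equation}\label{eq:speed}
\|S_sv_1-S_sv_2\|_*\le Ce^{c_1s}\|v_1-v_2\|_*
\end{equation}
for all bounded $v_1$, $v_2$ and $s\ge0$.

Set $b=c_1T+2$.
Let $v^c$ be equal to $v$ on $[-b\Lambda,(1+b)\Lambda)$ and to $\bar u$ elsewhere.
By \eqref{eq:speed},
\begin{equation}\label{eq:cut}
|S_sv-S_sv^c|\le Ce^{-2\Lambda}\quad\text{on }[0,\Lambda],\quad\text{for }s\le T\Lambda.
\end{equation}
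Moreover, $\TV(v^c)\le C[v]$ and $\|v^c-(v')^c\|_{L^1(\R)}\le C\|v-v'\|_1$.
If $\delta_1$ is small, Theorem \ref{thm:BB} with $\eps=1$ applies to $v^c$ and $(v')^c$.
The solutions it provides stay in $\Kcal$, so they coincide with $S_sv^c$ and $S_s(v')^c$.
With \eqref{eq:cut}, this yields the second bound in \eqref{eq:periodic}.

For $s\le1$, the first bound follows from Lemma \ref{lem:smooth} with $v'=v$.
For $s>1$, let $v^*$ be the periodic extension of $S_{s-1}v^c$ from $[0,\Lambda)$.
Then $[v^*]\le C[v]$ by Theorem \ref{thm:BB}, and $\|S_{s-1}v-v^*\|_1\le Ce^{-\Lambda}$ by \eqref{eq:cut}.
Lemma \ref{lem:smooth}, applied to $S_{s-1}v$ and $v^*$ at time $1$, gives the first bound.
Finally, $\|S_sv-\bar u\|_\infty\le[S_sv]\le\varrho$ if $\delta_1$ is small and $\Lambda$ is large.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:pde}]
Take $\delta\le\delta_1$, $\Lambda=1/\eps$, $v_0=u_0(\cdot/\Lambda)$ and $u^\eps(t,x):=S_{\Lambda t}v_0(\Lambda x)$.
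By Lemma \ref{lem:periodic}, $u^\eps$ takes values in $\Kcal_0$, where $\tilde F=F$, so it solves \eqref{eq:visc}.
By \eqref{eq:cut}, on $[0,T]\times[0,1]$ it is within $Ce^{-2/\eps}$ of the solution on the line with the truncated datum.
That datum does not depend on $\eps$, so the convergence follows from Theorem \ref{thm:BB}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:stab}}
Fix $h\in(0,1]$ such that $2\sqrt{2h}\,C_*\le\frac12$, and let $s_k=kh$.
Write $\eta'=\eta+\Lambda e^{-\Lambda}$.
We define a function $v$ on $Q$ that follows the semigroup between the times $s_k$ and jumps at these times.
Starting from $v(0)=v_0$, set
\[
v(s)=S_{s-s_k}v(s_k)\quad\text{for }s\in[s_k,s_{k+1}),\qquad v(s_k)=v(s_k-)+\zeta_k\quad\text{for }k\ge1.
\]
Here $\zeta_1=0$ and, with $R:=J-\tilde F(v)$,
\[
\zeta_k:=-\int_{s_{k-2}}^{s_{k-1}}\partial_yG_{s_k-s'}*R(s')\,ds',\qquad k\ge2.
\]
The definition is recursive, as $\zeta_k$ involves $v$ only before time $s_{k-1}$.
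Note that $R\in L^1(Q)$, because $\tilde F$ is bounded.
The jump $\zeta_k$ has mean zero.
The delay ensures that $s_k-s'\ge h$ in the integral, so
\begin{equation}\label{eq:zeta}
\|\zeta_k\|_1+\TV(\zeta_k)\le C\int_{s_{k-2}}^{s_{k-1}}\|R(s')\|_1\,ds'.
\end{equation}
For $s\in[s_k,s_{k+1})$, \eqref{eq:mild} gives
\[
v(s)=G_s*v_0-\int_0^s\partial_yG_{s-s'}*\tilde F(v(s'))\,ds'+\sum_{l=1}^kG_{s-s_l}*\zeta_l.
\]
The last sum equals $-\int_0^{s_{k-1}\vee0}\partial_yG_{s-s'}*R(s')\,ds'$.
Subtracting from \eqref{eq:ap1}, we find
\begin{equation}\label{eq:memory}
U(s)-v(s)=z(s)-\int_{s_{k-1}\vee0}^s\partial_yG_{s-s'}*R(s')\,ds'.
\end{equation}
Thus the difference depends on $R$ only through the last $2h$ units of time.

We prove by induction on $k$, as long as $s_k\le T\Lambda$, that
\begin{equation}\label{eq:induction}
[v(s_l)]\le\delta_1\quad(0\le l\le k),\qquad[v(s_l-)]\le\delta_1\quad(1\le l\le k).
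\end{equation}
This holds for $k=0$ if $\delta\le\delta_1$.
Assume it for some $k$ and let $\bar s=s_{k+1}\wedge T\Lambda$.
By Lemma \ref{lem:periodic}, $v$ takes values in $\Kcal_0$ before time $\bar s$.
There, \eqref{eq:ap2} gives $|R|\le C_*|U-v|+\rho$.
From \eqref{eq:memory} and Young's inequality in time,
\[
\int_0^{\bar s}\|U-v\|_1\,ds\le\|z\|_Q+2\sqrt{2h}\int_0^{\bar s}\|R\|_1\,ds\le\|z\|_Q+\|\rho\|_Q+\frac12\int_0^{\bar s}\|U-v\|_1\,ds.
\]
Combining this with \eqref{eq:zeta}, we get
\begin{equation}\label{eq:small}
\int_0^{\bar s}\|U-v\|_1\,ds+\sum_{l=1}^{k+1}\big(\|\zeta_l\|_1+\TV(\zeta_l)\big)\le C\eta.
\end{equation}
For $s\in[s_k,s_{k+1})$ with $s\le T\Lambda$, we have the telescopic identity
\[
v(s)-S_sv_0=\sum_{l=1}^k\Big(S_{s-s_l}v(s_l)-S_{s-s_l}v(s_l-)\Big).
\]
By \eqref{eq:induction}, Lemma \ref{lem:periodic} applies to each term.
As $k\le T\Lambda/h$,
\begin{equation}\label{eq:close}
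\|v(s)-S_sv_0\|_1\le C\sum_{l=1}^k\big(\|\zeta_l\|_1+e^{-\Lambda}\big)\le C\eta'.
\end{equation}
If $s_{k+1}\le T\Lambda$, apply Lemma \ref{lem:smooth} to $v(s_k)$ and $S_{s_k}v_0$ at time $h$.
By \eqref{eq:periodic} and \eqref{eq:close},
\[
[v(s_{k+1}-)]\le C\big([S_{s_k}v_0]+h^{-1/2}\|v(s_k)-S_{s_k}v_0\|_1\big)\le C(\delta+\eta').
\]
By \eqref{eq:small}, $[v(s_{k+1})]$ obeys a bound of the same form.
None of the constants depends on $k$ or $\Lambda$.
Since $\eta'\le2\delta$ for large $\Lambda$, we can choose $\delta$ so small that both bounds are at most $\delta_1$.
This closes the induction.

Hence \eqref{eq:small} holds with $\bar s=T\Lambda$, and \eqref{eq:close} holds for all $s\le T\Lambda$.
Integrating \eqref{eq:close} in time and adding \eqref{eq:small} completes the proof.
\qed

\appendix

\section{Computations concerning the microcanonical measures}

\subsection{Sharing of energy in a collision}

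\begin{lemma}\label{lem:triple}
There is $c=c(V)>0$ such that $m_{3,u}(e_1e_2)\ge c\,\mathfrak e^2$ for all $u=(\bar\omega,\mathfrak e)\in\overline\Ucal$.
\end{lemma}

\begin{proof}
The case $u\in\partial\Ucal$ is trivial, so let $E>0$.
By \eqref{eq:H}, $|\xi|$ is comparable to $\sqrt E$ on $\{H=E\}$.
In polar coordinates on the four-dimensional space $Y$, the direction $\vartheta=\xi/|\xi|$ has a density proportional to $|\xi|^3/(\vartheta\cdot\nabla H)$.
By \eqref{eq:H} again, this density lies between two positive constants.
Choose a unit vector $\ell\in\R^2$ orthogonal to $\bar\omega$.
Then $e_i\ge c|\omega_i|^2\ge c(\ell\cdot\xi_i)^2$, and
\[
m_{3,u}(e_1e_2)\ge cE^2\int(\ell\cdot\vartheta_1)^2(\ell\cdot\vartheta_2)^2\,d\vartheta\ge cE^2.
\]
The integral is positive, and independent of $\ell$ by rotation invariance.
As $\mathfrak e\le C(|\bar\omega|^2+E)$, this suffices when $E\ge c_0|\bar\omega|^2$, for any fixed $c_0>0$.
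If $c_0$ is small and $E<c_0|\bar\omega|^2$, then $|\xi|\le|\bar\omega|/2$, so $e_1e_2\ge c|\bar\omega|^4\ge c\,\mathfrak e^2$ on the whole surface.
\end{proof}

\subsection{Equivalence of ensembles}

\begin{lemma}\label{lem:ensembles}
For all large $n$ and all $u\in\Kcal$,
\[
\int\bigg|\frac1n\sum_{i=1}^{n-1}j_i-F(u)\bigg|\,dm_{n,u}\le\frac C{\sqrt n}.
\]
\end{lemma}

\begin{proof}
The characteristic function $\varphi_u(k)$, $k\in\R^3$, of $(r,p,e)$ under $\nu_u$ is the product of an integral over $r$ and an integral over $p$.
Let $A=1+|k_3|$.
The Gaussian integral over $p$ is bounded by $CA^{-1/2}$.
One integration by parts bounds the two integrals by $CA/|k_1|$ and $CA/|k_2|$, respectively.
Hence $|\varphi_u(k)|\le C(1+|k|)^{-1/3}$, uniformly in $u\in\Kcal$.
In particular $|\varphi_u|^{10}$ is integrable, and by continuity $|\varphi_u|$ stays away from $1$ outside any neighborhood of the origin.
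The third moments are bounded and the covariance is nondegenerate, again uniformly on $\Kcal$.

Let $\mathsf p_n$ be the density of $w_1+\dots+w_n$ under $\nu_u^{\otimes n}$.
The local central limit theorem \cite[Section 19]{BR76}, whose proof by Fourier inversion is uniform under these bounds, gives for large $n$
\[
\sup\mathsf p_n\le Cn^{-3/2},\qquad\mathsf p_n(nu)\ge cn^{-3/2}.
\]
Under $m_{n,u}$, the law of any $l\le n/2+1$ sites therefore has the bounded density
\[
\frac{\mathsf p_{n-l}(nu-w_1-\dots-w_l)}{\mathsf p_n(nu)}\le C
\]
with respect to $\nu_u^{\otimes l}$.
Split $\sum_{i<n}(j_i-F(u))$ into two sums, each depending on at most $n/2+1$ sites.
Under the product measure, the summands are centered and $1$-dependent with bounded variance.
So each sum has $L^1(m_{n,u})$ norm at most $C\sqrt n$.
The remaining term $F(u)/n$ is of lower order.
\end{proof}

\end{document}
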